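\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\usepackage[top=1.3in, bottom=1.3in, left=1.3in, right=1.3in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{remark}[equation]{Remark}

\def\Br{\mathrm{Br}}
\def\cd{\mathrm{cd}}
\def\PGL{\mathrm{PGL}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\gothm{\mathfrak{m}}

\subjclass[2020]{Primary 03C45, Secondary 12G05, 12L12, 16K50}

\begin{document}
\title{On the Brauer group of a stable field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{\emph{Stable fields, conics, Brauer groups, division rings}}

\begin{abstract}
In this article, we prove that every smooth conic over an infinite stable field has a rational point. Hence the Brauer group of such a field has no $2$-torsion. We also prove that the whole Brauer group vanishes if the field contains all roots of unity. As an application, a stable division ring of finite dimension over its centre has odd degree, and it is commutative if its centre contains all roots of unity.
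\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The stable fields conjecture asserts that an infinite field with a stable first-order theory is separably closed. It was recently proved in positive characteristic \cite{CFTY}, and it is open in characteristic zero. This article concerns one of its basic consequences, the vanishing of the Brauer group of a stable field. This is also the finite-dimensional case of the problem whether stable division rings are commutative. The following results are known.

\begin{enumerate}
\item Infinite $\omega$-stable fields \cite{Mac71} and infinite superstable fields \cite{CS80} are algebraically closed. Supersimple fields have trivial Brauer group \cite{PSW98}. These proofs use ordinal-valued ranks, which a stable field need not have.
\item In \cite{JTWY24}, Johnson, Tran, Walsberg and Ye prove that large stable fields are separably closed.
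\item Infinite stable fields of characteristic $p$ have no Artin--Schreier extensions. This is due to Scanlon, see \cite{KSW11}. In \cite{Mil11}, Milliet proves that stable division rings of characteristic $p$ have finite dimension over their centres.
\item In \cite{CFTY}, Conant, Freitag, Terry and Ye prove the conjecture for fields of positive characteristic and for ultraproducts of such fields, using the Frobenius map. They show that $\CC(t)$ is unstable, as do Dembner and Franklin \cite{DF}.
\end{enumerate}

To our knowledge, in characteristic zero it was not known whether a quaternion division algebra can be stable. We show that it cannot.

\subsection{Results on conics}
Our main result needs no hypothesis on ranks, on largeness or on the Galois group.

\begin{thm}\label{thm-conic}
Let $K$ be an infinite stable field. Then every smooth conic over $K$ has a $K$-rational point. Moreover $\Br(L)[2]=0$ for every finite extension $L/K$, and $\cd_{2}(K)\leq 1$.
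\end{thm}

Here is the idea of the proof. Suppose that the group $H$ of norms from $K(\sqrt{m})$ is a proper subgroup of $K^{\times}$. In a suitable coordinate, the cube map on the one-dimensional torus attached to $\sqrt{-3m}$ is the R\'edei function \cite{Red46}
$$s\longmapsto \frac{s}{3}\cdot\frac{s^{2}-9m}{s^{2}-m}.$$
Its even iterates preserve the class of $s$ modulo $H$. Definability of types then allows us to recover all these iterates, up to $2$-torsion, from a single formula, and this contradicts the descending chain condition. The use of a self-map whose iterates preserve multiplicative cosets is taken from \cite{CFTY}, where the map is a power of Frobenius and $H$ is the group of $q$-th powers.

\subsection{Results on odd torsion}
For odd primes we obtain the same conclusion in the presence of roots of unity.

\begin{thm}\label{thm-roots}
Let $K$ be an infinite stable field and $\ell$ a prime. Suppose that $K(\mu_{\ell})$ contains all roots of unity of $\ell$-power order. Then $\Br(L)[\ell]=0$ for every finite extension $L/K$, and $\cd_{\ell}(K)\leq 1$.

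In particular, a stable field containing all roots of unity has trivial Brauer group and cohomological dimension at most $1$.
\end{thm}

Without roots of unity, we prove that the Brauer group vanishes locally.

\begin{thm}\label{thm-local}
Let $K$ be an infinite stable field and let $\Omega/K$ be an algebraic extension carrying a non-trivial henselian valuation. Then $\Br(\Omega)=0$.
\end{thm}

Thus the $2$-primary part of the problem is settled completely, and so is the whole problem for fields containing $\QQ^{\mathrm{ab}}$. We do not decide whether a stable field with few roots of unity can have Brauer classes of odd order, see Remark \ref{rem-odd}. We do not prove the stable fields conjecture itself. Consequences for Galois groups, division rings and fraction fields of Noetherian domains are given in Section \ref{sec-app}.

\subsection{Notations and conventions}
Fields may carry additional structure, and definable means definable with parameters. A family of sets is \emph{uniformly definable} if its members are defined by one formula with varying parameters. We use the same letter for a definable set and for the set given by the same formula in an elementary extension. For a multiplicative abelian group $G$, we write $G^{e}$ for the subgroup of $e$-th powers and $G[e]$ for the $e$-torsion. We write $\cd_{\ell}(K)$ for the cohomological $\ell$-dimension of the absolute Galois group of $K$.

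An infinite stable field of positive characteristic is separably closed \cite[Theorem 1.1]{CFTY}, so the three theorems hold for it. In Sections \ref{sec-prelim}--\ref{sec-odd}, $K$ therefore denotes a stable field of characteristic zero. The proofs in this case do not depend on that theorem.

\section{Generic elements and norm groups}\label{sec-prelim}

\subsection{Review of stability}
Stability means that no formula $\varphi(y,z)$ has the \emph{order property}. That is, in no elementary extension are there sequences $(y_{i})_{i\geq 0}$ and $(z_{j})_{j\geq 0}$ such that $\varphi(y_{i},z_{j})$ holds exactly when $i>j$. In particular there is no infinite strictly descending chain of uniformly definable sets. A finite extension of $K$ is interpretable in $K$, so it is again stable. We need three standard results.

\begin{theorem}\label{facts}\hfill
\begin{enumerate}
\item \textup{(\cite[II.2]{She90})} For every formula $\varphi(x;y)$ there is a formula $\psi(y;z)$ with the following property. For every tuple $a$ in an elementary extension of $K$, the set of tuples $b$ from $K$ satisfying $\varphi(a;b)$ is defined by $\psi(y;c)$ for some tuple $c$ from $K$.
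\item \textup{(\cite{BS76})} The intersection of a uniformly definable family of subgroups of $K^{\times}$ equals the intersection of a finite subfamily.
\item \textup{(\cite[Theorem 5.10]{Poi01})} The additive and the multiplicative group of $K$ are connected, and they have the same unique generic type.
\end{enumerate}
\end{theorem}

An element of an elementary extension of $K$ is called \emph{generic} if it realizes the generic type over $K$. It is then transcendental over $K$. By $(3)$, the generic type is invariant under translations, dilations and inversion. Hence
\begin{equation}\label{moebius}
\text{if $x$ is generic and $\gamma\in\PGL_{2}(K)$, then $\gamma(x)$ is generic.}
\end{equation}
This is the only property of generic elements that we use, besides the fact that they all have the same type over $K$.

\subsection{Split functions of a generic element}
The second part of the next lemma, for functions of degree one, is the observation behind \cite[Proposition 2.4]{CFTY}. We need it in higher degree.

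\begin{lemma}\label{split}
Let $H$ be a proper definable subgroup of $K^{\times}$ and let $x$ be generic.
\begin{enumerate}
\item We have $x\notin H$.
\item Let $F\in K(X)^{\times}$ have all its zeros and poles in $\PP^{1}(K)$, and suppose that one of them is simple. Then $F(x)\notin H$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$ If $x\in H$, then $gx\in H$ for every $g\in K^{\times}$ by \eqref{moebius}. Hence $H=K^{\times}$, a contradiction.

$(2)$ Suppose that $F(x)\in H$. Then $F(x')\in H$ for every generic $x'$. By \eqref{moebius} we may change the coordinate so that $0$ is a simple zero or pole and $\infty$ is neither a zero nor a pole. Thus
$$F(X)=c\prod_{i=0}^{n}(X+d_{i})^{e_{i}},$$
where the $d_{i}\in K$ are distinct, $d_{0}=0$, $e_{0}=\pm1$ and $\sum_{i}e_{i}=0$. For $i,j\geq 1$ we have
$$F(d_{i}x)=c\prod_{k=0}^{n}(d_{i}x+d_{k})^{e_{k}},\qquad F(d_{j}/x)=c\prod_{k=0}^{n}(d_{k}x+d_{j})^{e_{k}},$$
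where the second formula uses $\sum_{k}e_{k}=0$. In the following quotient, the constant $c$ and all factors $(d_{i}x+d_{j})^{e_{i}e_{j}}$ with $i,j\geq 1$ cancel:
\begin{equation*}
\frac{\prod_{i\geq1}F(d_{i}x)^{e_{i}}}{\prod_{j\geq1}F(d_{j}/x)^{e_{j}}}
=\frac{\prod_{i\geq1}(d_{i}x)^{e_{0}e_{i}}}{\prod_{j\geq1}d_{j}^{\,e_{0}e_{j}}}
=x^{-e_{0}^{2}}=x^{-1}.
\end{equation*}
The elements $d_{i}x$ and $d_{j}/x$ are generic, so the left-hand side lies in $H$. This contradicts $(1)$.
\end{proof}

\subsection{Norm groups and symbols}\label{symbols}
Let $\ell$ be a prime and assume that $\mu_{\ell}\subset K$. For $a\in K^{\times}$, let $N_{a}\subset K^{\times}$ be the group of norms of units of the \'etale algebra $K[T]/(T^{\ell}-a)$. The groups $N_{a}$ are uniformly definable and contain $(K^{\times})^{\ell}$. After a primitive $\ell$-th root of unity is fixed, cyclic algebras define a bimultiplicative skew-symmetric symbol $(a,b)\in\Br(K)[\ell]$, and
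\begin{equation}\label{norm-symbol}
b\in N_{a}\iff (a,b)=0\iff a\in N_{b},
\end{equation}
see \cite[Chapter 4]{GS06}. We use the following two facts about any field of characteristic zero.
\begin{enumerate}
\item If the field contains $\mu_{\ell}$, then the $\ell$-torsion of its Brauer group is generated by symbols. This is the Merkurjev--Suslin theorem \cite[Theorem 2.5.7]{GS06}.
\item If the Brauer groups of all its finite extensions have no $\ell$-torsion, then its cohomological $\ell$-dimension is at most $1$ \cite[II.2.3]{Ser97}.
\end{enumerate}

\section{Conics over a stable field}\label{sec-conic}
In this section $\ell=2$. We suppose that $H=N_{m}$ is a proper subgroup of $K^{\times}$ for some $m\in K^{\times}$, and we derive a contradiction. Note that $m$ is not a square. We write $y\equiv y'$ if $y$ and $y'$ are non-zero field elements with $y/y'\in H$.

\subsection{A one-dimensional torus}
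Put $\delta=-3m$ and let $K[\omega]$ be the quadratic \'etale algebra with $\omega^{2}=\delta$, which may be split. Consider the group
$$G=K[\omega]^{\times}/K^{\times}.$$
For the class $g$ of $\alpha+\beta\omega$ we put $s(g)=\alpha/\beta\in\PP^{1}(K)$. This identifies $G$ with the definable set $\{s\in\PP^{1}(K): s^{2}\neq\delta\}$. The identity has coordinate $\infty$, and the element $\epsilon$ with coordinate $0$ has order $2$. Each $G[e]$ with $e\geq1$ is finite, because $G$ is the group of $K$-points of a torus. Multiplying out gives
\begin{equation}\label{law}
s(gh)=\frac{s(g)s(h)+\delta}{s(g)+s(h)}.
\end{equation}
Writing $s=s(g)$, we obtain
\begin{equation}\label{powers}
s(g^{2})^{2}-\delta=\Big(\frac{s^{2}-\delta}{2s}\Big)^{2},\qquad
s(g^{3})=\frac{s(s^{2}+3\delta)}{3s^{2}+\delta}=\frac{s}{3}\cdot\frac{s^{2}-9m}{s^{2}-m}.
\end{equation}

We fix a point $t$ of $G$ in an elementary extension such that $s(t)$ is generic. Multiplication by $g\in G$ acts on the coordinate $s$ through $\PGL_{2}(K)$. By \eqref{moebius},
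\begin{equation}\label{translate}
\text{$tg$ and $t$ have the same type over $K$ for every $g\in G$.}
\end{equation}

\begin{lemma}\label{invariance}\hfill
\begin{enumerate}
\item If $b$ is a power of $9$, then $s(t^{b})\equiv s(t)$.
\item If $d\in G$ and $s(td)\equiv s(t)$, then $d\in\{1,\epsilon\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$ Let $g$ be a point of $G$ in an elementary extension, with $s=s(g)$ transcendental over $K$. Both $s^{2}-9m$ and $s^{2}-m$ lie in $N_{m}$. By \eqref{powers} we get $s(g^{3})\equiv s(g)/3$, and $s(g^{3})$ is again transcendental. Since $9\in H$, it follows that $s(g^{9})\equiv s(g)$. Now iterate.

$(2)$ If $d\notin\{1,\epsilon\}$, then $c=s(d)$ lies in $K^{\times}$. By \eqref{law} we have $s(td)/s(t)=F(s(t))$ with
$$F(X)=\frac{cX+\delta}{X(X+c)}.$$
All zeros and poles of $F$ are rational, and $0$ is a simple pole. Hence $F(s(t))\notin H$ by Lemma \ref{split}.
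\end{proof}

\subsection{Uniform definability of powers}
For a single $b$ the map $g\mapsto g^{b}$ is of course definable. The point of the next proposition is that one formula serves for infinitely many exponents.

\begin{proposition}\label{uniform}
The subgroups $G^{2(b-1)}$, where $b$ runs through the powers of $9$, are uniformly definable.
\end{proposition}

\begin{proof}
Let $\varphi(x,y;g,h)$ be the formula $s(xg)\equiv s(yh)$, and put
$$S_{b}=\{(g,h)\in G\times G:\ \varphi(t,t^{b};g,h)\}.$$
By Theorem \ref{facts}$(1)$, applied to the tuples $(t,t^{b})$, the sets $S_{b}$ are uniformly definable in $K$. The same is therefore true of their stabilizers
$$\Gamma_{b}=\{\gamma\in G\times G:\ \gamma S_{b}=S_{b}\},$$
which are subgroups of $G\times G$. By Lemma \ref{invariance}$(1)$ we have $(1,1)\in S_{b}$, and so $\Gamma_{b}\subset S_{b}$.

Let $a\in G$. By \eqref{translate}, the pairs $(t,t^{b})$ and $(ta,t^{b}a^{b})$ have the same type over $K$. Hence $(g,h)\in S_{b}$ if and only if $(ag,a^{b}h)\in S_{b}$. This means that
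\begin{equation}\label{graph}
(a,a^{b})\in\Gamma_{b}\quad\text{for all $a\in G$.}
\end{equation}

Conversely, let $(g,h)\in\Gamma_{b}$ and put $d=hg^{-b}$. By \eqref{graph} we have $(1,d)\in\Gamma_{b}$, and then
$$(d,1)=(d,d^{b})\cdot(1,d)^{-b}\in\Gamma_{b}\subset S_{b}.$$
Thus $s(td)\equiv s(t^{b})\equiv s(t)$. Lemma \ref{invariance}$(2)$ gives $d^{2}=1$, so that $(h/g)^{2}=g^{2(b-1)}$. Together with \eqref{graph}, this shows that
$$G^{2(b-1)}=\{(h/g)^{2}:\ (g,h)\in\Gamma_{b}\}.$$
The right-hand side is uniformly definable.
\end{proof}

\begin{corollary}\label{divisible}
We have $G=G^{2}$.
\end{corollary}

\begin{proof}
Put $b_{j}=9^{2^{j}}$ and $e_{j}=2(b_{j}-1)$. Then $e_{j+1}=(b_{j}+1)e_{j}$ is divisible by $2e_{j}$, so
$$G^{e_{j}}\supset G^{2e_{j}}\supset G^{e_{j+1}}.$$
By Proposition \ref{uniform} and stability, the chain $(G^{e_{j}})_{j}$ is not strictly descending. Hence $G^{e}=G^{2e}$ for some $e\geq1$. It follows that $G=G^{2}\cdot G[e]$, so $G^{2}$ has finite index in $G$.

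The same finitely many cosets cover $G$ in every elementary extension, and $t$ lies in one of them. For $g\in G$, the point $tg$ lies in the same coset by \eqref{translate}. Therefore $g\in G^{2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-conic}}
By Corollary \ref{divisible} and the first formula of \eqref{powers}, $s^{2}-\delta$ is a square for every $s\in K$. Taking $s=0$ gives $-\delta=r^{2}$ with $r\in K^{\times}$. So $s^{2}+r^{2}$ is a square for every $s$, and by scaling every sum of two squares in $K$ is a square.

If $-1$ is a square, then
$$m=\Big(\frac{m+1}{2}\Big)^{2}-\Big(\frac{m-1}{2}\Big)^{2}$$
is a square, which is false. If $-1$ is not a square, then every positive integer is a square in $K$ and no negative integer is. The formula ``$y-z$ is a non-zero square'' then has the order property, witnessed by $y_{i}=i$ and $z_{j}=j$. This contradicts stability.

We have shown that $N_{m}=K^{\times}$ for all $m\in K^{\times}$. Every smooth conic has an equation $X^{2}-mY^{2}=cZ^{2}$ with $m,c\in K^{\times}$, so it has a rational point. By \eqref{norm-symbol} all quaternion symbols over $K$ vanish. The same holds over each finite extension of $K$, since it is stable. The remaining assertions follow from the two facts in \S\ref{symbols}. \qed

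\section{Brauer classes of odd order}\label{sec-odd}
The arguments of this section apply to every prime $\ell$.

\subsection{Fields with roots of unity}
Here we exhibit the order property directly. As with the marked isogenies of \cite{CFTY} and \cite{DF}, the order comes from divisibility by powers of a prime.

\begin{proposition}\label{ladder}
Suppose that $K$ contains all roots of unity of $\ell$-power order. Then $N_{a}=K^{\times}$ for every $a\in K^{\times}$.
\end{proposition}

\begin{proof}
Suppose that $N_{a}\neq K^{\times}$. Let $x$ be generic, and put $y_{i}=x^{\ell^{i}}$ and $z_{j}=a^{\ell^{j}}$ for $i,j\geq0$. We show that
\begin{equation*}
1-y_{i}z_{j}\in N_{a}\iff i>j,
\end{equation*}
which contradicts stability.

\emph{The case $i>j$}: We have $y_{i}z_{j}=w^{\ell^{j}}$ with $w=ax^{\ell^{i-j}}$. Hence
$$1-y_{i}z_{j}=\prod_{\zeta\in\mu_{\ell^{j}}}(1-\zeta w).$$
Each $\zeta$ is an $\ell$-th power in $K$, so $\zeta w=av^{\ell}$ for some $v\in K(x)$. The non-zero element $1-av^{\ell}$ is the norm of $1-vT$. So each factor lies in $N_{a}$.

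\emph{The case $i\leq j$}: We have $y_{i}z_{j}=w^{\ell^{i}}$ with $w=a^{\ell^{j-i}}x$, and $w$ is generic. The polynomial $1-X^{\ell^{i}}$ has simple zeros, all of which lie in $K$. By Lemma \ref{split}, $1-y_{i}z_{j}\notin N_{a}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-roots}]
Let $L/K$ be finite. Proposition \ref{ladder} applies to $L'=L(\mu_{\ell})$, so $\Br(L')[\ell]=0$ by \eqref{norm-symbol} and the Merkurjev--Suslin theorem. The degree $[L':L]$ is prime to $\ell$, so $\Br(L)[\ell]$ injects into $\Br(L')[\ell]$. Hence $\Br(L)[\ell]=0$, and $\cd_{\ell}(K)\leq1$ by \S\ref{symbols}.
\end{proof}

\begin{remark}\label{rem-odd}
In Section \ref{sec-conic} we avoided roots of unity by twisting a torus so that its non-trivial $3$-torsion points generate the given quadratic extension. A one-dimensional torus has only quadratic twists, so that argument does not reach an arbitrary cyclic extension of odd degree. We do not know how to remove the hypothesis of Theorem \ref{thm-roots} for odd $\ell$.
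\end{remark}

\subsection{Henselian extensions}
We first observe that a proper definable subgroup contains no neighbourhood of $1$.

\begin{lemma}\label{open}
Let $\gothm$ be the maximal ideal of a non-trivial valuation ring of $K$, not assumed to be definable, and let $c\in K^{\times}$. A definable subgroup $H\subset K^{\times}$ containing $1+c\gothm$ equals $K^{\times}$.
\end{lemma}

\begin{proof}
Choose $0\neq\pi\in\gothm$. For every $y\in K^{\times}$, one of $y$ and $1/y$ lies in the valuation ring, so $1+c\pi y\in H$ or $1+c\pi/y\in H$. This last statement is first order, so it also holds for a generic $y$. Both elements are then generic by \eqref{moebius}, and Lemma \ref{split}$(1)$ shows that $H$ is not proper.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
Let $v$ be the valuation of $\Omega$, and suppose that $\Br(\Omega)[\ell]\neq0$. We may replace $\Omega$ by $\Omega(\mu_{\ell})$, which is henselian and of degree prime to $\ell$. Then there is a non-zero symbol $(a,b)$ over $\Omega$. Replacing $K$ by the finite extension $K(\mu_{\ell},a,b)$, and $a$ by $a^{-1}$ if necessary, we may assume that $\mu_{\ell}\subset K$, that $a,b\in K$ and that $v(a)\geq0$. Since $\Omega/K$ is algebraic, $v$ is non-trivial on $K$. Let $\gothm\subset K$ be its maximal ideal and put $U=1+a\ell^{4}\gothm$. By Theorem \ref{facts}$(2)$ there are $m_{1},\dots,m_{n}\in U$ with
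\begin{equation}\label{finite-int}
\bigcap_{m\in U}N_{m}=N_{m_{1}}\cap\dots\cap N_{m_{n}}.
\end{equation}

By Hensel's lemma there are $\theta_{i}\in\Omega$ with $\theta_{i}^{\ell}=m_{i}$ and $v(\theta_{i}-1)>v(a\ell^{3})$. Consider the \'etale algebra $B=K[T_{1},\dots,T_{n}]/(T_{1}^{\ell}-m_{1},\dots,T_{n}^{\ell}-m_{n})$ and its elements
$$e=\prod_{i=1}^{n}\frac{1+T_{i}+\dots+T_{i}^{\ell-1}}{\ell},\qquad z=1+(a-1)e.$$
The $\ell^{n}$ homomorphisms $\sigma\colon B\rightarrow\Omega$ of $K$-algebras are given by $T_{i}\mapsto\zeta_{i}\theta_{i}$ with $\zeta_{i}\in\mu_{\ell}$. Work modulo the elements of valuation greater than $v(a\ell^{2})$. Then $\sigma(e)$ is congruent to $1$ if all $\zeta_{i}=1$, and to $0$ otherwise. So $\sigma(z)$ is congruent to $a$ for one $\sigma$, and to $1$ for all the others. The norm $r=\prod_{\sigma}\sigma(z)\in K$ therefore satisfies $v(r/a-1)>v(\ell^{2})$. By Hensel's lemma, $r/a$ is a non-zero $\ell$-th power in $\Omega$. Hence $(r,b)=(a,b)\neq0$ over $\Omega$, and so $b\notin N_{r}$.

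On the other hand, $r\in N_{m_{i}}$ for every $i$ by transitivity of norms. By \eqref{finite-int} and \eqref{norm-symbol} we get $U\subset N_{r}$. Lemma \ref{open} gives $N_{r}=K^{\times}$, a contradiction.
\end{proof}

\section{Applications to fields and division rings}\label{sec-app}

\subsection{Galois groups and torsors}

\begin{corollary}\label{galois}
Let $K$ be a stable field of characteristic zero.
\begin{enumerate}
\item Every quadratic form over $K$ in at least three variables has a non-trivial zero, and every element of $K$ is a sum of two squares.
\item The Sylow $2$-subgroups of the absolute Galois group of $K$ are free pro-$2$ groups.
\item Suppose that $K$ contains all roots of unity, or that $K$ is algebraic over $\QQ$. Then $\Br(K)=0$, the absolute Galois group of $K$ is projective, and every torsor under a connected linear algebraic group over $K$ has a rational point.
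\end{enumerate}
\end{corollary}

\begin{proof}
Part $(1)$ follows from Theorem \ref{thm-conic}. So does $(2)$, since a pro-$2$ group of cohomological dimension at most $1$ is free \cite[I.4.2]{Ser97}.

For $(3)$ it suffices to show that all finite extensions $L/K$ have trivial Brauer group. Indeed, $K$ then has cohomological dimension at most $1$, which is equivalent to projectivity \cite[I.3.4, I.5.9]{Ser97}. Over a perfect field with this property, torsors under connected linear groups are trivial \cite[Theorem 1.9]{Ste65}.

If $K$ contains all roots of unity, we apply Theorem \ref{thm-roots}. Suppose that $K$ is algebraic over $\QQ$ and that $0\neq\alpha\in\Br(L)$. Write $L$ as an increasing union of number fields $k_{n}$, with $\alpha$ coming from $k_{0}$. By the Albert--Brauer--Hasse--Noether theorem, the places of $k_{n}$ at which $\alpha$ is non-zero form a finite non-empty set. An element of the inverse limit of these sets is a place of $L$. If it is archimedean, then $L$ embeds in the real numbers, contradicting $(1)$. Otherwise $\alpha$ is non-zero over the henselization of $L$ at this place, contradicting Theorem \ref{thm-local}.
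\end{proof}

\subsection{Division rings}

\begin{corollary}
Let $D$ be a stable division ring of dimension $n^{2}$ over its centre $K$. Then $n$ is odd. If $K$ contains all roots of unity or is algebraic over $\QQ$, then $D=K$.
\end{corollary}

\begin{proof}
The centre is definable in $D$, so it is stable. If it is finite, then $D=K$ by Wedderburn's theorem. In general, every prime divisor of $n$ divides the order of the class of $D$ in $\Br(K)$ \cite[Chapter 4]{GS06}. The claims follow from Theorem \ref{thm-conic}, Theorem \ref{thm-roots} and Corollary \ref{galois}$(3)$.
\end{proof}

\subsection{Fields of fractions}
Finally we confirm the stable fields conjecture for a class of fields that need not be large or finitely generated.

\begin{corollary}
Let $K$ be a field of characteristic zero with a valuation whose value group $\Gamma$ satisfies $[\Gamma:2\Gamma]>2$. Then $K$ is unstable in the language of rings. In particular, the fraction field of a Noetherian domain of characteristic zero and Krull dimension at least $2$ is unstable.
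\end{corollary}

\begin{proof}
Choose $a,b\in K^{\times}$ whose values are independent in $\Gamma/2\Gamma$. For $X,Y,Z\in K$, the non-zero terms among $X^{2}$, $aY^{2}$ and $bZ^{2}$ have distinct values. So the conic $X^{2}-aY^{2}=bZ^{2}$ has no rational point, and Theorem \ref{thm-conic} applies.

Let $A$ be a Noetherian domain as in the statement, and choose primes $\mathfrak{q}\subset\mathfrak{p}$ of heights $1$ and $2$. By the Krull--Akizuki theorem, the fraction field of $A$ has a discrete valuation ring dominating $A_{\mathfrak{q}}$, whose residue field $\kappa$ is finite over the fraction field of $A/\mathfrak{q}$. The same theorem, applied to $(A/\mathfrak{q})_{\mathfrak{p}}$, gives a discrete valuation on $\kappa$. The composite valuation has value group $\ZZ^{2}$.
\end{proof}

\begin{thebibliography}{JTWY24}

\bibitem[BS76]{BS76} J.~T. Baldwin and J.~Saxl, \emph{Logical stability in group theory}, J. Austral. Math. Soc. Ser. A \textbf{21} (1976), 267--276.

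\bibitem[CS80]{CS80} G.~Cherlin and S.~Shelah, \emph{Superstable fields and groups}, Ann. Math. Logic \textbf{18} (1980), 227--270.

\bibitem[CFTY]{CFTY} G.~Conant, J.~Freitag, C.~Terry and J.~Ye, \emph{Progress on the stable fields conjecture}, preprint (2026), arXiv:2611.31356.

\bibitem[DF]{DF} S.~Dembner and C.~Franklin, \emph{$\CC(t)$ has the strict order property}, preprint (2026), arXiv:2611.30227.

\bibitem[GS06]{GS06} P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Stud. Adv. Math. 101, Cambridge University Press, 2006.

\bibitem[JTWY24]{JTWY24} W.~Johnson, C.-M. Tran, E.~Walsberg and J.~Ye, \emph{The \'etale-open topology and the stable fields conjecture}, J. Eur. Math. Soc. \textbf{26} (2024), 4033--4070.

\bibitem[KSW11]{KSW11} I.~Kaplan, T.~Scanlon and F.~O. Wagner, \emph{Artin--Schreier extensions in NIP and simple fields}, Israel J. Math. \textbf{185} (2011), 141--153.

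\bibitem[Mac71]{Mac71} A.~Macintyre, \emph{On $\omega_{1}$-categorical theories of fields}, Fund. Math. \textbf{71} (1971), 1--25.

\bibitem[Mil11]{Mil11} C.~Milliet, \emph{Stable division rings}, J. Symbolic Logic \textbf{76} (2011), 348--352.

\bibitem[PSW98]{PSW98} A.~Pillay, T.~Scanlon and F.~O. Wagner, \emph{Supersimple fields and division rings}, Math. Res. Lett. \textbf{5} (1998), 473--483.

\bibitem[Poi01]{Poi01} B.~Poizat, \emph{Stable groups}, Math. Surveys Monogr. 87, American Mathematical Society, 2001.

\bibitem[R\'ed46]{Red46} L.~R\'edei, \emph{\"Uber eindeutig umkehrbare Polynome in endlichen K\"orpern}, Acta Sci. Math. (Szeged) \textbf{11} (1946), 85--92.

\bibitem[Ser97]{Ser97} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[She90]{She90} S.~Shelah, \emph{Classification theory and the number of non-isomorphic models}, 2nd ed., North-Holland, 1990.

\bibitem[Ste65]{Ste65} R.~Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES \textbf{25} (1965), 49--80.

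\end{thebibliography}

\end{document}
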